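\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
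\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pd}{\partial}
\newcommand{\np}{\nabla^{\perp}}
\newcommand{\Li}{\Lambda^{-1}}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Local density of global smooth solutions to SQG]{Global smooth solutions to SQG are locally dense\\ among all incompressible transport flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the global smooth solutions of the unforced, inviscid surface quasi-geostrophic (SQG) equation are dense among all smooth solutions, for the topology of $C^\infty$ convergence on compact sets. In fact, any smooth scalar transported by any bounded smooth incompressible velocity field is such a limit, together with its velocity field. The approximating solutions are $C^\infty$, have compact support, exist for all positive times, and converge exponentially to stationary solutions. The construction steers the scalar with concentrated vortices, which are in turn guided by large, nearly circular rings. The resulting singular limit is solved exactly by working in a sector of complex times.
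\end{abstract}

\maketitle

\section{Introduction}

We consider the inviscid surface quasi-geostrophic (SQG) equation in the plane,
\begin{equation}\label{E.SQG}
\left\{
\begin{aligned}
&\pd_t\theta+u\cdot\nabla\theta=0,\\
&u=\np\psi,\qquad \psi=\Li\theta,
\end{aligned}
\right.
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$ and $\np=(\pd_2,-\pd_1)$. It describes the boundary temperature of a rapidly rotating stratified fluid. Since the work of Constantin, Majda and Tabak \cite{CMT}, it has also served as a model for the three-dimensional Euler equations. Data in $H^s$, $s>2$, generate a unique local solution. The known conservation laws are too weak to continue it for all times.

The global smooth solutions found so far are special. Rotating solutions were constructed by Castro, C\'ordoba and G\'omez-Serrano \cite{CCG}, and traveling ones by Gravejat and Smets \cite{GS}; see also \cite{ADPMW,CQZZ,GGS}. Castro, Fern\'andez and Garc\'ia \cite{CFG} recently obtained nonradial stationary solutions of finite energy from the half-Yamabe equation. All of these keep their shape. Castro, Faraco, Mengual and Solera \cite[Corollary 1.3]{CFMS} found global solutions that change shape. These are small perturbations of a particular unstable radial vortex and belong to $H^m$ for a prescribed finite $m$. The $C^\infty$ case is raised there as a question.

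This leaves two basic questions. How large is the set of global smooth solutions? What kind of motion can they display? We answer both on bounded regions of space-time. There, the only constraint on limits of global smooth solutions is that the scalar be transported by an incompressible flow.

\begin{theorem}\label{T.main}
Let $T>0$, and let $\Theta$ and $U$ be a smooth function and a bounded smooth vector field on $[0,T]\times\RR^2$ such that
\begin{equation}\label{E.transport}
\pd_t\Theta+U\cdot\nabla\Theta=0,\qquad \operatorname{div}U=0 .
\end{equation}
For every ball $B\subset\RR^2$, every $k\in\mathbb N$ and every $\ep>0$, there is a solution $\theta\in C^\infty([0,\infty)\times\RR^2)$ of \eqref{E.SQG}, supported in a fixed compact subset of $\RR^2$, such that
\begin{equation}\label{E.approx}
\|\theta-\Theta\|_{C^k([0,T]\times B)}+\|u-U\|_{C^k([0,T]\times B)}<\ep .
\end{equation}
Moreover, there are a stationary solution $\theta_\infty\in C_c^\infty(\RR^2)$ and $\kappa>0$ such that
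\begin{equation}\label{E.decay}
\|\theta(t)-\theta_\infty\|_{H^n}\le C_ne^{-\kappa t}\qquad\text{for all } t\ge0\text{ and all }n\in\mathbb N .
\end{equation}
\end{theorem}

No relation between $U$ and $\Theta$ is assumed other than \eqref{E.transport}, and \eqref{E.transport} is clearly necessary. In particular, we can take for $\Theta$ any solution of SQG, whether or not it becomes singular after time $T$.

\begin{corollary}\label{C.dense}
Let $\theta$ solve \eqref{E.SQG}, with $\theta\in C([0,T];H^n(\RR^2))$ for all $n$. There are smooth, compactly supported solutions $\theta^{(m)}$ of \eqref{E.SQG}, defined for all $t\ge0$, such that $(\theta^{(m)},u^{(m)})\to(\theta,u)$ with all derivatives, uniformly on compact subsets of $[0,T]\times\RR^2$.
\end{corollary}

Theorem \ref{T.main} also shows that the particle trajectories of a global smooth solution can follow any compactly supported area-preserving isotopy of $B$, with any accuracy. Thus any finite amount of stretching, mixing or gradient growth, in any given time, is compatible with global regularity. If $\Theta$ depends on time in $B$ and $\ep$ is small, then $\theta$ is neither stationary, rotating nor traveling. This gives the $C^\infty$ solutions asked for in \cite{CFMS}, although their limit need not be radial. Indeed, for $U=0$ the proof gives a limit $\theta_\infty$ that is close on $B$ to the arbitrary function $\Theta$.

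Let us be clear about the scope of the result. The approximation is local in space. We have no bound on the size of $\theta$ outside $B$ or on the diameter of its support, and the theorem does not decide whether a given datum generates a global solution. The result also depends on the nonlocality of $\Lambda$. It is false for the two-dimensional Euler equation, because the relation $\omega=\operatorname{curl}u$ passes to local limits.

\subsection{Strategy of the proof}
The starting point is that potentials $\Li f$ with $f$ supported away from $B$ are dense in $C^k(\overline B)$. This is the phenomenon discovered by Dipierro, Savin and Valdinoci \cite{DSV}; see also \cite{GSU}. Approximation theorems of Runge type have been used in fluid mechanics to build stationary flows \cite{EP} and boundary controls \cite{GH}. In our problem there is no control. The exterior source must itself solve \eqref{E.SQG}, it is affected by the fluid it steers, and the whole solution must remain smooth forever.

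We first study a reduced system of vortex-wave type \cite{MP}. A smooth scalar $\vt$, which we call the \emph{core}, interacts with point vortices $z_1,\dots,z_N$ in a \emph{time-independent} external stream function $P$:
\begin{equation}\label{E.reduced}
\left\{
\begin{aligned}
&\pd_t\vt+\np\Big(\Li\vt+P+\sum_i\gamma_iK(\cdot-z_i)\Big)\cdot\nabla\vt=0,\\
&\dot z_i=\np\Big(\Li\vt+P+\sum_{j\ne i}\gamma_jK(\cdot-z_j)\Big)(z_i).
\end{aligned}
\right.
\end{equation}
Here $K(x)=(2\pi|x|)^{-1}$. Small monotone displacements of strong vortices produce approximately any time-dependent field on the core. Since a vortex visits each point of its path only once, its whole timetable can be encoded in $P$. Each path ends at a saddle point, and the core ends at a stationary state. We choose this state with zero velocity near the critical points of the scalar in $B$. This avoids hyperbolic stagnation points in the core, and it is what yields $C^\infty$ solutions.

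We then replace the point vortices by small smooth vortices, and $P$ by the field of finitely many large rings. To do this, we write $P$ as a sum of radial polynomials with different centers, none of which exerts a net force on the limiting configuration. Each of them is generated by one ring.

The fluid inside the small vortices and the rings rotates very fast, and we do not know that these structures are stable. We therefore look for solutions that are holomorphic in a sector of complex times. In that class the fast rotation is an elliptic operator, and the contraction mapping theorem gives an exact solution for all $t>0$ at once.

Several tools come from earlier work. The change of variables that makes the core equation semilinear follows Lin and Zeng \cite{LZ}. The analyticity of the Lagrangian formulation of SQG is in the spirit of Constantin, Vicol and Wu \cite{CVW}. Smooth vortices are described by their level sets as in \cite{CCG}, and the passage from step profiles to smooth ones is inspired by \cite{CFMS}. For the desingularization of relative equilibria of point vortices, see \cite{ADPMW,HW}.

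\subsection{Organization of the paper}
Section \ref{S.prelim} contains three preliminary lemmas. In Section \ref{S.reduced} we solve the approximation problem for \eqref{E.reduced}. In Section \ref{S.gluing} we turn that solution into a global classical solution of \eqref{E.SQG}. In Section \ref{S.smooth} we show that it is smooth and conclude the proof of Theorem \ref{T.main}. The radial profiles that we use are constructed in Appendix \ref{S.profiles}.

\subsection{Notation}
We write $(a,b)^\perp=(b,-a)$, and $\ell_V(x)=V\cdot x^\perp$, so that $\np\ell_V=V$. The $H^n$ norm is $\|\cdot\|_n$. For a disc $\DD$, the space $H^n_\DD$ consists of the functions or vector fields in $H^n(\RR^2)$ supported in $\overline\DD$. Spaces are complexified whenever holomorphy is discussed. For $z\in\CC^2$ we set $z^2=z\cdot z$, with the bilinear dot product, and $K(z)=(2\pi)^{-1}(z^2)^{-1/2}$ when $\re z^2>0$. The data of Theorem \ref{T.main} are fixed throughout, and $s:=k+10$.

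\section{Preliminary results}\label{S.prelim}

Let $n\ge4$ be an integer. Let $\cO^n\subset H^n_\DD$ be the open set of $\CC^2$-valued maps $\xi$ for which $\Phi=\id+\xi$ satisfies $\re(\Phi(x)-\Phi(x'))^2\ge c|x-x'|^2$ for some $c>0$. Set
\[
\cK_\Phi f(x):=\int K(\Phi(x)-\Phi(x'))f(x')\,dx' .
\]
If $\xi$ is real, then $\Phi$ is a diffeomorphism. For $\theta=q\circ\Phi^{-1}$, a change of variables gives
\begin{equation}\label{E.pullback}
(\Li\theta)\circ\Phi=\cK_\Phi(q\det D\Phi),\qquad (\np\Li\theta)\circ\Phi=\cK_\Phi(\np q\cdot\nabla\Phi).
\end{equation}
The next lemma shows that these expressions lose no derivatives of $\Phi$.

\begin{lemma}\label{L.analytic}
The map $\xi\mapsto\cK_\Phi$ is holomorphic from $\cO^n$ to the bounded operators $H^{n-1}_\DD\to H^n(\DD)$.
\end{lemma}

\begin{proof}
The kernel is holomorphic in $\xi$ and locally uniformly $O(|x-x'|^{-1})$. Hence the map is holomorphic with values in the bounded operators on $L^2(\DD)$, and it suffices to prove local boundedness in the stronger norm.

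Since $\Phi\in C^2$, the $x$-gradient of the kernel equals
\[
D\Phi(x)^{T}\nabla K\big(D\Phi(x)(x-x')\big)+O(|x-x'|^{-1}).
\]
The first term is odd and homogeneous of degree $-2$ in $x-x'$, with bounds uniform in $x$. By the method of rotations \cite{CZ}, $\cK_\Phi$ maps $L^2$ to $H^1$. The matrix $D\Phi$ is invertible, because $D\Phi^TD\Phi$ has positive definite real part. Integrating by parts, and summing over repeated indices, we get
\[
\pd_i\cK_\Phi f=\pd_i\Phi_j\;\cK_\Phi\big(\pd_l[(D\Phi^{-1})_{lj}f]\big).
\]
The boundary terms on small circles around $x$ tend to zero, because their leading part is odd. Multiplication by $D\Phi^{\pm1}$ is bounded on $H^m$ for $0\le m\le n-1$. By induction, $\cK_\Phi:H^{m-1}_\DD\to H^m(\DD)$ is bounded for $1\le m\le n$, locally uniformly in $\xi$.
\end{proof}

We need the following form of the approximation property of \cite{DSV,GSU}.

\begin{lemma}\label{L.Runge}
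Let $O$ be a nonempty open set disjoint from $\overline\DD$. For every $n$, the functions $\pd_1K(\cdot-y)$, $y\in O$, span a dense subspace of $C^n(\overline\DD)$.
\end{lemma}

\begin{proof}
Let $\mu$ be a distribution supported in $\overline\DD$ that annihilates these functions. Then $\nu=K*\pd_1\mu$ vanishes in $O$. By analyticity it vanishes outside $\overline\DD$. Thus $i\zeta_1\widehat\mu(\zeta)=|\zeta|\widehat\nu(\zeta)$ for real $\zeta$, where $\widehat\mu$ and $\widehat\nu$ are entire. Restricting to real lines through the origin gives $\widehat\nu=0$, and so $\mu=0$. We conclude by the Hahn--Banach theorem.
\end{proof}

We now introduce the spaces of functions of complex time. For $0<\beta<\pi/4$, let
\[
\Sigma:=\{t\in\CC\setminus\{0\}:|\arg t|<\beta\},\qquad \Gamma:=\{\rho\, e^{\pm i(\pi/2-\beta)}:\rho\ge0\}.
\]
Given a Hilbert space $X$, let $\cA(X)$ be the space of holomorphic $g:\Sigma\to X$ with
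\[
\|g\|_{\cA}^2:=\sup_{|\omega|<\beta}\int_0^\infty\|g(\rho e^{i\omega})\|^2\,d\rho<\infty .
\]
For $\kappa>0$, the Banach space $\cH_\kappa(X)$ is defined by the norm $\|e^{\kappa t}g\|_\cA+\|(e^{\kappa t}g)'\|_\cA$.

We use the Paley--Wiener theorem for sectors \cite{DA}, in the following form: \emph{the map
\begin{equation}\label{E.PW}
\widehat g\mapsto\int_\Gamma e^{-\mu t}\,\widehat g(\mu)\,d\mu
\end{equation}
is bounded from $L^2(\Gamma;X)$ to $\cA(X)$ and has a bounded right inverse.} Let us recall why. The Laplace transform of an $L^2$ function is square integrable on the rays of the right half-plane, uniformly, which gives boundedness. Conversely, $g\in\cA(X)$ is the Cauchy integral of an $L^2$ density on $\pd\Sigma$, by Cauchy's formula on smaller sectors and weak compactness. Writing $(t-\tau)^{-1}=\int e^{-\mu(t-\tau)}d\mu$ along the appropriate ray of $\Gamma$ identifies $\widehat g$ with the Fourier transform of this density.

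\begin{lemma}\label{L.sector}
The following hold, with constants independent of $X$.
\begin{itemize}
\item[(i)] For $t\in\Sigma$ and $\tau\ge0$ we have $\|g(t)\|\le e^{-\kappa\re t}\|g\|_{\cH_\kappa}$ and $\|g(\cdot+\tau)\|_{\cH_\kappa}\le C_\beta e^{-\kappa\tau}\|g\|_{\cH_\kappa}$.
\item[(ii)] Let $M_1$ be a bounded operator and $M_0$ a closed operator in $X$. Suppose that $M_0-(\kappa+\mu)M_1$ has an inverse of norm at most $C_*$ for every $\mu\in\Gamma$. Then $M_1\pd_t+M_0$ has a right inverse on $\cH_\kappa(X)$ of norm at most $C_\beta C_*$.
\item[(iii)] Let $g_0\in\cH_\kappa(X)$. Let $\cN$ be a holomorphic map into a Hilbert space, bounded by $\eta$ on the $d$-neighborhood of $g_0(\Sigma)$. Then $g\mapsto\cN(g)-\cN(0)$ is holomorphic from $\{\|g-g_0\|_{\cH_\kappa}<d/8\}$ to $\cH_\kappa$. This map and its first two derivatives are bounded by $C\eta$, where $C$ depends only on $d$, $\kappa$ and $\|g_0\|_{\cH_\kappa}$.
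\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the Sobolev inequality on rays and from \eqref{E.PW}. For (ii), represent $(1-\pd_t)(e^{\kappa t}g)$ by \eqref{E.PW}. Since $e^t\notin\cA$, this gives
\[
g(t)=\int_\Gamma e^{-(\kappa+\mu)t}\,\frac{\widehat g(\mu)}{1+\mu}\,d\mu,\qquad \|\widehat g\|_{L^2}\le C_\beta\|g\|_{\cH_\kappa}.
\]
The right inverse is obtained by inserting $(M_0-(\kappa+\mu)M_1)^{-1}$ in the integral.

For (iii), Cauchy's estimates give $\|\cN(x)-\cN(0)\|\le C\eta\|x\|/d$ and $\|D\cN(x)\|\le C\eta/d$ on the $d/2$-neighborhood of $g_0(\Sigma)$. By (i), the map is bounded by $C\eta$ on the ball of radius $d/4$. It is holomorphic there, because its evaluations at each $t$ are. Cauchy's estimates then bound its derivatives.
\end{proof}

We call $g$ \emph{real} if $g(\bar t)=\overline{g(t)}$. All our equations have real coefficients. Averaging a right inverse with its conjugate, we may assume that it preserves real functions.

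\section{The reduced system}\label{S.reduced}

\subsection{The target and its stationary endpoint}\label{SS.target}
Write $U=\np\Psi$. Choose $R$ so that every trajectory of $U$ meeting $[0,T]\times\overline B$ stays in $B_{R-1}$. Multiply $\Psi$ by a cutoff supported in $B_R$ and equal to $1$ on $B_{R-1}$, and extend it smoothly in time. Redefine $\Theta$ by transporting $\Theta(0)$ with the new field. This does not change $(\Theta,U)$ on $[0,T]\times B$.

After translating time by one unit and renaming $T$, we may assume that the approximation is required on $[1,T]\times B$, that $\Psi$ is defined for $t\ge0$, and that $\Psi=0$ for $t\ge T+1$.

Fix a constant $a_*$ with $\Theta-a_*>3$ on $\overline{B_R}$. Choose $h_*\in C^\infty(\RR^2)$ such that:
\begin{itemize}
\item $h_*=\Theta(T+1,\cdot)-a_*$ on $B_R$, and $h_*>3$ on $\overline{B_{R+1}}$;
\item $h_*$ is radial with $\pd_rh_*<0$ for $R+1\le|x|<R+2$;
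\item $h_*=-3$ for $|x|\ge R+2$.
\end{itemize}
From now on $\DD:=B_{R+3}$, and $\chi\in C_c^\infty(\DD)$ equals $1$ on $B_{R+2}$. Fix a smooth function $F$ with $0\le F'\le1$, $F(h)=0$ for $h\le-1$, and $F(h)=h$ for $h\ge1$. Put $G(h):=h-F(h)$, which vanishes for $h\ge1$.

The scalar $F(h)$ is stationary whenever the total stream function equals $-G(h)$ near its support. For $h=h_*$ this is achieved by the external stream function
\[
E_*:=-G(h_*)-\Li F(h_*).
\]
This degenerate state persists under perturbations of $E_*$.

\begin{lemma}\label{L.core}
There is a smooth map $E\mapsto h[E]$, from a neighborhood of $E_*$ in $C^\infty(\overline\DD)$ to $C^\infty(\overline\DD)$, such that $h[E_*]=h_*$ and $h=h[E]$ solves
\[
G(h)+\Li F(h)+E=0\quad\text{in }B_{R+2}.
\]
Here $F(h)$ is supported in $B_{R+2}$ and extended by zero.
\end{lemma}

\begin{proof}
Regard $\DD$ as a subset of a large flat torus. Let $\mathsf N=\chi\Li\chi$ and $\mathcal P(h)=G(h)+\mathsf NF(h)$. We solve $\mathcal P(h)=\mathcal P(h_*)-\chi(E-E_*)$ by the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. It states that a smooth tame map on the smooth functions of a compact manifold has a smooth local inverse, provided that its derivative is invertible at all nearby points, with a continuous and tame family of inverses.

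Let $\|h-h_*\|_4$ be small, and set $a=G'(h)$ and $b=F'(h)$. Then $a,b\ge0$, $a+b=1$, and $b$ is supported in a fixed compact subset of $B_{R+2}$. The linearized equation is
\begin{equation}\label{E.linCore}
av+\mathsf N(bv)=g .
\end{equation}
Testing with $bv$ gives $\int abv^2+\|bv\|^2_{\dot H^{-1/2}(\RR^2)}=\int gbv$, so $\|bv\|_{-1/2}\lesssim\|g\|_{1/2}$. Equation \eqref{E.linCore} then bounds $av$. Since $v=av+bv$,
\begin{equation}\label{E.low}
\|v\|_{-1/2}\lesssim\|g\|_{1/2}.
\end{equation}

Let $J=(4-\Delta)^{1/2}$. On functions supported in that compact set, $\mathsf N-J^{-1}$ acts as an operator of order $-2$. Write $J^{-1}(bv)=J^{-1}v-J^{-1}(av)$ and apply $(1-J^{-1})^{-1}$ to \eqref{E.linCore}. For integers $n\ge1$ we obtain
\begin{equation}\label{E.precond}
av+(J-1)^{-1}v=g_1,\qquad \|g_1\|_{n+1/2}\lesssim\|g\|_{n+1/2}+\|v\|_{n-1}+\|h\|_{n+3}\|v\|_0 .
\end{equation}
Let $J_\zeta$ be the symbol of $J$. Symmetrizing in Fourier variables gives
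\[
\langle av,J^{2n}v\rangle-\int a|J^nv|^2=c\sum_{\zeta,\zeta'}\widehat a(\zeta-\zeta')\,(J_\zeta^n-J_{\zeta'}^n)^2\,\widehat v(\zeta')\overline{\widehat v(\zeta)}.
\]
For $|\zeta'|\le|\zeta|$ we have $(J_\zeta^n-J^n_{\zeta'})^2\lesssim|\zeta-\zeta'|^2J_\zeta^{n-1}(J_{\zeta'}^{n-1}+|\zeta-\zeta'|^{n-1})$. So the sum is bounded by $C\|v\|_{n-1}(\|v\|_{n-1}+\|h\|_{n+3}\|v\|_0)$. Testing \eqref{E.precond} with $J^{2n}v$ and using $a\ge0$, we get
\[
\|v\|_{n-1/2}\lesssim\|g\|_{n+1/2}+\|v\|_{n-1}+\|h\|_{n+3}\|v\|_0 .
\]
The middle term is absorbed by interpolation with \eqref{E.low}. The case $n=1$ gives $\|v\|_0\lesssim\|g\|_2$, and then
\[
\|v\|_{n-1}\le C_n\big(\|g\|_{n+1}+\|h\|_{n+3}\|g\|_2\big).
\]

These estimates hold uniformly if $\epsilon v$, with $0<\epsilon<1$, is added to the left side of \eqref{E.linCore}. That operator is Fredholm of index zero on each $H^n$, and it is injective. Letting $\epsilon\to0$ solves \eqref{E.linCore} for every smooth $g$. The estimates show that the inverse is tame and continuous in $(h,g)$.
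\end{proof}

\subsection{A semilinear formulation}
For distinct points $y=(y_1,\dots,y_N)$ outside $\overline\DD$, set
\[
\bar E=P+\sum_i\gamma_iK(\cdot-y_i),\qquad h=h[\bar E],\qquad \bar\vt=F(h),\qquad \bar u=\np(\Li\bar\vt+\bar E),
\]
whenever $\bar E$ is close to $E_*$. Let $\cW(y,P)\in\RR^{2N}$ be the right side of the second line of \eqref{E.reduced} at $(\bar\vt,y)$. If $\cW(y,P)=0$, then $(\bar\vt,y)$ is a stationary solution, and we call $(h,y)$ an \emph{equilibrium}. It is \emph{nondegenerate} if $\pd_y\cW$ is invertible.

Fix a smooth $\varpi$ with $\varpi=0$ on $(-\infty,-2]$ and $\varpi=1$ on $[-3/2,\infty)$, and define
\[
w:=-\varpi(h)\np G(h).
\]
Then $w=\bar u$ near $\supp\bar\vt$. For $h$ close to $h_*$, the field $w$ is supported in an annulus foliated by regular closed level curves of $h$. In action-angle variables its flow has the form $(I,\alpha)\mapsto(I,\alpha+t\omega(I))$. Hence all derivatives of this flow grow at most polynomially in time.

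We write the core as $\vt=\bar\vt\circ\Phi^{-1}$, with $\Phi=\id+\xi$. Given an external stream function $E(t,x)$, consider
\begin{equation}\label{E.xi}
\pd_t\xi+w\cdot\nabla\xi=\chi\,(u\circ\Phi-\bar u),\qquad u=\np(\Li\vt+E).
\end{equation}
Near $\supp\bar\vt$ this says that $(\pd_t+w\cdot\nabla)\Phi=u\circ\Phi$. Applying $\pd_t+w\cdot\nabla$ to the identity $\vt\circ\Phi=\bar\vt$, we see that \eqref{E.xi} implies $\pd_t\vt+u\cdot\nabla\vt=0$.

Now take $E=P+\sum_i\gamma_iK(\cdot-z_i)$ and $Y=(\xi,z-y)\in\cX^n:=H^n_\DD\times\CC^{2N}$. Let $\cV(Y)$ consist of $\chi\,u\circ\Phi$ and the velocities of the vortices. Then \eqref{E.reduced} follows from
\begin{equation}\label{E.Y}
\pd_tY+\cT Y=\cG(Y),\qquad \cT Y:=(w\cdot\nabla\xi,0),\qquad \cG(Y):=\cV(Y)-\cV(0).
\end{equation}
For all $h$ in a fixed neighborhood of $h_*$ we have
\begin{equation}\label{E.group}
\|e^{t\cT}\|\le Ce^{|t|}\quad\text{on }\cX^s\text{ and on }\cX^{s+1},\qquad t\in\RR .
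\end{equation}

Let $\cU^n\subset\cX^n$ be the open set where $\xi\in\cO^n$, $\re(z_i-z_j)^2>0$ for $i\neq j$, and $\re(z_i-\Phi(x))^2>0$ for $x\in\overline\DD$. By \eqref{E.pullback} and Lemma \ref{L.analytic}, $\cG$ is a holomorphic map $\cU^n\to\cX^n$ if $P$ is a polynomial. If $P$ is only smooth, then $\cG$ is smooth on the real points. Thus \eqref{E.Y} is solved in both time directions by Duhamel's formula.

\subsection{Solution of the reduced problem}

\begin{proposition}\label{P.reduced}
There are $N\ge3$, nonzero circulations $\gamma_i$, a polynomial $P$, a nondegenerate equilibrium $(h,y)$, numbers $\kappa,\beta_0>0$, and a real solution $Y^0$ of \eqref{E.Y} on $[0,\infty)$ with the following properties.
\begin{itemize}
\item[(a)] $\|\vt+a_*-\Theta\|_{C^k([1,T]\times B)}+\|u-U\|_{C^k([1,T]\times B)}<\ep/2$.
\item[(b)] For $0<\beta<\beta_0$, we have $Y^0\in\cH_\kappa(\cX^{s+1})$, and the closure of $Y^0(\Sigma)$ is a compact subset of $\cU^{s+1}$.
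\item[(c)] Let $0<\beta<\beta_0$, and let $\cT'$ be the transport operator associated with any $h'$ close to $h$. Then
\[
\cL:=\pd_t+\cT'-D\cG(Y^0(t))
\]
has a right inverse on $\cH_\kappa(\cX^s)$, bounded uniformly in $h'$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{The required external field.}
Let $\Phi^\sharp(t)$ be the flow of $\np\Psi$ with $\Phi^\sharp(T+1)=\id$. Put $\vt^\sharp=F(h_*)\circ(\Phi^\sharp)^{-1}$, so that $\vt^\sharp=\Theta-a_*$ in $B_R$. Define
\[
E^\sharp:=\Psi-G(h_*)-\Li\vt^\sharp ,
\]
which equals $E_*$ for $t\ge T+1$. We have $G(h_*)=0$ in $B_R$ and $\Phi^\sharp=\id$ outside $B_R$. Hence $\Phi^\sharp-\id$ solves \eqref{E.xi} with $h=h_*$, $\bar E=E_*$ and $E=E^\sharp$, and its velocity is $U$ in $B$.

Set $T_1=T+3$. By continuous dependence there is $\ep_1>0$ with the following property. Suppose that $T'\in[T_1,T_1+1]$ and
\begin{equation}\label{E.tolerance}
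\|E-E^\sharp\|_{C^k([0,T'];C^{s+3}(\overline\DD))}<\ep_1,\qquad\|\xi(T')\|_{s+1}<\ep_1 .
\end{equation}
Then \eqref{E.xi} can be solved backward from $T'$ to $0$, and (a) holds. The time derivatives in (a) are estimated by differentiating the equation.

\smallskip\noindent
\textbf{Step 2.} \emph{The vortices.}
We approximate $E^\sharp-E_*$ by sums of products of functions of $t$ and functions of $x$, and then apply Lemma \ref{L.Runge}. This gives an approximation, in the norm of \eqref{E.tolerance}, by a finite sum $\sum a_i(t)\pd_1K(x-y_i)$. The points $y_i$ lie in $\{x_1>R+4\}$, and the smooth functions $a_i$ vanish for $t\ge T+2$.

Each $a_i$ is a difference of two smooth nonincreasing functions vanishing for $t\ge T_1$. Split each term accordingly and move the points slightly. The approximation then takes the form
\[
-\sum_{i=1}^N\epsilon_i\varphi_i(t)\,\pd_1K(x-y_i),\qquad\epsilon_i=\pm1,
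\]
where $\varphi_i'\le0$, $\varphi_i=0$ for $t\ge T_1$, and the $y_i$ have distinct second coordinates. Adding terms with $\varphi_i=0$, we may assume $N\ge3$.

Let $\gamma_i=\epsilon_i\gamma$ and $z_i^\sharp(t)=y_i+\gamma^{-1}\varphi_i(t)e_1$. As $\gamma\to\infty$, the function $\sum_i\gamma_i[K(\cdot-z_i^\sharp)-K(\cdot-y_i)]$ converges to the sum above. Fix $\gamma$ so that it is within $\ep_1/2$ of $E^\sharp-E_*$. The paths $z_i^\sharp$ trace disjoint horizontal segments.

\smallskip\noindent
\textbf{Step 3.} \emph{The motion for large times.}
Near $\overline\DD$, define $P_0=E_*-\sum_i\gamma_iK(\cdot-y_i)$. Near the $i$-th segment, let $P_0$ be a quadratic polynomial with
\[
\np P_0(x)=v_i+\lambda\operatorname{diag}(-1,1)(x-y_i).
\]
The vectors $v_i$ are chosen so that $(h_*,y)$ is an equilibrium. Let $\cS$ act as $\operatorname{diag}(-1,1)$ on each vortex and as zero on $\xi$. Both $\cG-\lambda\cS$ and $\pd_y\cW-\lambda\cS$ are independent of $\lambda$. Therefore, near $Y=0$ in $\cX^s$ and in $\cX^{s+1}$,
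\begin{equation}\label{E.gap}
\|D\cG(Y)-\lambda\cS\|\le C_0,
\end{equation}
with $C_0$ independent of $\lambda$. We take $\lambda$ large in terms of $C_0$, $N$, the constant in \eqref{E.group} and $\|\pd_y\cW-\lambda\cS\|$. In particular, the equilibrium is nondegenerate. We set $\kappa:=2\lambda/3$.

Let $\pi$ be the projection onto the first coordinates of the $N$ vortices, and let $\cG_1=\cG-\lambda\cS$. For small $p$ in the range of $\pi$, consider the Lyapunov--Perron equation
\[
Y(t)=e^{-\lambda t}p+\int_0^te^{-\lambda(t-\tau)}\pi\cG_1(Y(\tau))\,d\tau-\int_t^\infty e^{(t-\tau)(\lambda\cS-\cT)}(1-\pi)\cG_1(Y(\tau))\,d\tau .
\]
In the norm $\sup_{t\ge0}e^{\kappa t}\|Y(t)\|_{\cX^{s+1}}$, the right side has Lipschitz constant $O(1/\lambda)$ near zero. Its fixed point $Y_p$ solves \eqref{E.Y}, and
\begin{equation}\label{E.tail}
\|Y_p(t)-e^{-\lambda t}p\|_{\cX^{s+1}}\le C\lambda^{-1}|p|\,e^{-\kappa t}.
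\end{equation}

\smallskip\noindent
\textbf{Step 4.} \emph{Encoding the paths in the external field.}
Take $p=(p_0,\dots,p_0)$ with $p_0>0$ small. Let $z_i^p(t)$ be the vortex positions in $Y_p(t-T_1)$, and let $T'=T_1+1/\lambda$. Choose a smooth $\varsigma$ with $|\varsigma'|\le2\lambda$, equal to $0$ near $(-\infty,T_1]$ and to $1$ near $[T',\infty)$. Define
\[
z_i(t)=(1-\varsigma)\big(z_i^\sharp(t)+p_0e^{-\lambda(t-T_1)}e_1\big)+\varsigma\, z_i^p(t).
\]
By \eqref{E.tail} and \eqref{E.Y}, for $t\ge T_1$ we have
\[
z_i-y_i=p_0\big(e^{-\lambda(t-T_1)}e_1+O(1/\lambda)\big),\qquad \dot z_i=-p_0\big(\lambda e^{-\lambda(t-T_1)}e_1+O(1)\big).
\]
Hence the first coordinate $z_{i,1}$ has negative derivative on $[0,T_1+2/\lambda]$, and $z_{i,1}(t)\le z_{i,1}(T')$ for all $t\ge T'$. Also $y_{i,1}<z_{i,1}(T')$.

For $t\ge T'$, let $\xi$ be the first component of $Y_p(t-T_1)$. Continue it backward by \eqref{E.xi}, with $E=P_0+\sum_i\gamma_iK(\cdot-z_i)$. For small $p_0$, \eqref{E.tolerance} holds, and so does (a).

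The equation for $z_i$ in \eqref{E.reduced} now holds up to an error that vanishes near $[T',\infty)$. The arc $z_i([0,T'])$ is a graph over the variable $x_1$. We can therefore cancel the error by adding to $P_0$, near the $i$-th segment, a function $\alpha_1(x_1)+\alpha_2(x_1)x_2$ that vanishes for $x_1\le z_{i,1}(T')$. Indeed, the two components of the prescribed gradient along the arc determine $\alpha_2$ and $\alpha_1'$.

Call the resulting function $P_1$. It is at least of class $C^{k+4}$, since each time derivative of $Y$ costs one space derivative and $s=k+10$. It agrees with $P_0$ near $\overline\DD$, near the points $y_i$, and along the paths for $t\ge T'$. Thus $(\xi,z-y)$ solves \eqref{E.Y} exactly on $[0,\infty)$, with the field $P_1$.

\smallskip\noindent
\textbf{Step 5.} \emph{Passing to a polynomial.}
Let polynomials $P$ converge to $P_1$, in $C^\infty$ near $\overline\DD$ and in $C^{k+4}$ near the segments. By nondegeneracy, they have nondegenerate equilibria converging to $(h_*,y)$. The maps $\cG$ converge in $C^1$ near the closure of the trajectory. The groups $e^{t\cT}$ converge strongly and satisfy \eqref{E.group}. Moreover, \eqref{E.gap} holds with $C_0+1$ on a fixed small ball. Hence the fixed points $Y_p$ converge, for each sufficiently small $p$.

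For large $t_0$, the solution of Step 4 equals $Y_p(t-t_0)$ on $[t_0,\infty)$, with $p$ as small as we wish. Continuous dependence on $[0,t_0]$ then gives solutions for the fields $P$ that converge to it. Fix $P$ so close to $P_1$ that (a) still holds. Denote its equilibrium by $(h,y)$ and the solution by $Y^0$.

\smallskip\noindent
\textbf{Step 6.} \emph{Proof of (b).}
Now $\cG$ is holomorphic, and so is $p\mapsto Y_p(0)$ for small complex $p$. For large $t$ we have $Y^0(t)=Y_{p(t)}(0)$, where
\[
\dot p=\pi\cG(Y_p(0))=-\lambda p+O(|p|),
\]
with an implicit constant independent of $\lambda$. We integrate this holomorphic ODE along rays. After increasing $t_0$, it extends $Y^0$ to $\{|\arg(t-t_0)|<\pi/4\}$. There $Y^0$ and $\pd_tY^0$ are $O(e^{-\frac56\lambda\re t})$.

The backward flow of \eqref{E.Y} over the time $t_0+1$ is a holomorphic map near $Y^0([t_0+1,2t_0+3])$. Applying it to $Y^0(t+t_0+1)$ extends $Y^0$ to a complex neighborhood of $[0,t_0+2]$. The two regions cover $\overline\Sigma$ when $\beta$ is small. Since $\kappa<5\lambda/6$, (b) follows. Equation \eqref{E.Y} holds in $\Sigma$ by the identity theorem.

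\smallskip\noindent
\textbf{Step 7.} \emph{Proof of (c).}
Let $M_0=\cT'-D\cG(0)$. For $\mu\in\Gamma$, the inverse of $\cT'-\lambda\cS-\kappa-\mu$ is $O(1/\lambda)$. This follows from \eqref{E.group} and from $|\pm\lambda-\kappa-\mu|\ge\frac\lambda3\cos\beta$. By \eqref{E.gap}, the same is true for $M_0-\kappa-\mu$. Lemma \ref{L.sector} gives a right inverse $\cR_0$ of $\pd_t+M_0$ on $\cH_\kappa$.

We also have $\|e^{\tau M_0}\|\le Ce^{(\lambda+C)\tau}$ for $\tau\ge0$, where $\lambda+C<2\kappa$. Hence
\[
\cR_1g(t):=-\int_0^\infty e^{\tau M_0}g(t+\tau)\,d\tau
\]
is a right inverse of $\pd_t+M_0$ on $\cH_{j\kappa}$, of norm $O(1/j)$, for every $j\ge2$.

Multiplication by $\cB(t)=D\cG(Y^0(t))-D\cG(0)$ maps $\cH_{j\kappa}$ to $\cH_{(j+1)\kappa}$, with a bound independent of $j$. The inclusion $\cH_{j\kappa}\subset\cH_\kappa$ has norm $O(j)$. So the $j$-th term of $\sum_{j\ge0}(\cR_1\cB)^j\cR_0$ has norm at most $C^{j+1}/j!$ on $\cH_\kappa$. The sum is a right inverse of $\cL=\pd_t+M_0-\cB$.
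\end{proof}

\section{From the reduced system to the SQG equation}\label{S.gluing}

We fix the objects given by Proposition \ref{P.reduced}.

\subsection{Splitting the external field}
Let $\fm=\bar\vt\,dx+\sum_i\gamma_i\delta_{y_i}$. We test the stationary equations with $x$ and with $|x|^2$. The mutual interactions cancel, because $\nabla K(x)$ is odd and parallel to $x$. What remains says that $P$ exerts no force and no torque on $\fm$:
\begin{equation}\label{E.balance}
\int\nabla P\,d\fm=0,\qquad\int x^\perp\cdot\nabla P\,d\fm=0 .
\end{equation}

\begin{lemma}\label{L.split}
There is a finite family of at least two distinct points $(c_j)_{j\in\cJ}$ with the following property. Let
\[
\cZ:=\Big\{\sigma\in(\RR^2)^\cJ:\ \sum_j\sigma_j=0,\ \ \sum_jc_j^\perp\cdot\sigma_j=0\Big\}.
\]
There are polynomials $P_j^\sigma$ in $|x-c_j|^2$, depending affinely on $\sigma\in\cZ$, such that
\[
\sum_jP_j^\sigma=P\qquad\text{and}\qquad\int\nabla P_j^\sigma\,d\fm=\sigma_j .
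\]
\end{lemma}

\begin{proof}
Choose $c^0$ so that the distances $r_i=|y_i-c^0|$ are positive and distinct, and three of the directions $n_i=(y_i-c^0)/r_i$ are pairwise nonparallel. We claim that the five functionals $Q\mapsto\int\pd^\alpha Q\,d\fm$, $1\le|\alpha|\le2$, are linearly independent on the polynomials in $|x-c^0|^2$.

Suppose that $\int(\mathsf S:\nabla^2Q+b\cdot\nabla Q)\,d\fm=0$ for all such $Q$, with $\mathsf S$ symmetric. By density, this also holds for $Q=\varphi((|x-c^0|-r_i)/\epsilon)$, with $\varphi\in C_c^\infty(\RR)$. The term of order $\epsilon^{-2}$ gives $n_i\cdot\mathsf Sn_i=0$ for all $i$, so $\mathsf S=0$. The term of order $\epsilon^{-1}$ then gives $b=0$. This proves the claim.

Write $Q_{c,l}=|x-c|^{2l}$. Fix $d\ge\deg P$ so that the five functionals are independent on the span of $Q_{c,0},\dots,Q_{c,d}$ for $c=c^0$. This remains true for $c$ in a small disc $O$ around $c^0$. Let $(c_j)$ be a $(6d+1)\times(6d+1)$ grid in $O$.

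Consider the linear map $(P_j)\mapsto\big(\sum_jP_j,(\int\nabla P_j\,d\fm)_j\big)$, where each $P_j$ ranges over the span of $Q_{c_j,0},\dots,Q_{c_j,d}$. We must show that its range contains $\{P\}\times\cZ$. Let $(\Upsilon,(-v_j)_j)$ be a linear functional that annihilates the range, and set
\[
\Upsilon_l(c)=\Upsilon(Q_{c,l}),\qquad \mathbf f_l(c)=\int\nabla Q_{c,l}\,d\fm .
\]
Then $\Upsilon_l(c_j)=v_j\cdot\mathbf f_l(c_j)$ for all $j$ and all $l\le d$.

The $3\times3$ minors of the matrix with rows $(\Upsilon_l(c),\mathbf f_l(c))$ are polynomials in $c$ of degree at most $6d$. They vanish on the grid, and hence identically. The last two columns are independent in $O$. So there is a unique smooth field $v$ on $O$ with $\Upsilon_l=v\cdot\mathbf f_l$ for all $l\le d$, and it satisfies $v(c_j)=v_j$.

Now $\Delta\Upsilon_l=4l^2\Upsilon_{l-1}$ and $\Delta\mathbf f_l=4l^2\mathbf f_{l-1}$. Taking the Laplacian in $c$ of $\Upsilon_l=v\cdot\mathbf f_l$ therefore gives
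\[
\int\big(-2\nabla v(c):\nabla^2Q_{c,l}+\Delta v(c)\cdot\nabla Q_{c,l}\big)\,d\fm=0,\qquad l\le d .
\]
By independence, the symmetric part of $\nabla v$ vanishes. Thus $v(c)=a+bc^\perp$ for some $a\in\RR^2$ and $b\in\RR$, and $\sum_jv_j\cdot\sigma_j=0$ on $\cZ$.

The identity $\Upsilon_l=v\cdot\mathbf f_l$ is now polynomial in $c$, so it holds for all $c$. It says that $\Upsilon(Q)=\int(a+bx^\perp)\cdot\nabla Q\,d\fm$ for every $Q=Q_{c,l}$ with $l\le d$. The span of these polynomials contains
\[
(-2e\cdot x)^l=\lim_{\tau\to\infty}\tau^{-l}(|x-\tau e|^2-\tau^2)^l,\qquad |e|=1,\quad l\le d,
\]
and so it contains $P$. By \eqref{E.balance}, $\Upsilon(P)=0$. Hence the functional annihilates $\{P\}\times\cZ$, as required.
\end{proof}

\subsection{Linear theory for fast vortices}
Let $q\in C_c^\infty(\RR^2)$ be radial. Suppose that $\nabla q$ is supported in the interior of a finite union $S$ of closed annuli centered at $0$, with $0\notin S$. We use polar coordinates $(r,\alpha)$. Let $\Pi$ subtract the mean in $\alpha$, and let $H^s_\sharp(S):=\Pi H^s(S)$. Define
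\[
\Omega:=\frac{(\Li q)'}{r},\qquad Af:=\Omega f-\Li\Big(\frac{q'f}{r}\Big),\quad f\in H^s_\sharp(S).
\]
Translation invariance gives $Ax_1=Ax_2=0$. The following result is proved in Appendix \ref{S.profiles}.

\begin{proposition}\label{P.profiles}
For every $M\ge1$ there is such a pair $(q^M,S)$ with $\int q^M\ne0$, $\Omega\ne0$ on $S$, $\ker A=\operatorname{span}\{x_1,x_2\}$, and
\[
q^M(0)=0,\qquad \Li q^M(x)=\Li q^M(0)+O(|x|^{2M+2})\quad\text{as }x\to0 .
\]
\end{proposition}

For these profiles, let $X:=\{f\in H^s_\sharp(S):\int f\nabla q^M=0\}$. Since $\int q^M\ne0$, we have $H_\sharp^s(S)=X\oplus\ker A$. The operator $A$ is symmetric for the bilinear form $\int fg\,(q^M)'/r\,dx$, so its range lies in $X$. It is a compact perturbation of multiplication by the real, nonvanishing function $\Omega$. Hence $A$ is invertible on $X$, and its nonreal spectrum is countable.

We may therefore fix $\beta\in(0,\beta_0)$ such that, \emph{for every $M$}, the lines $e^{\pm i\beta}\RR$ miss the spectrum of $A|_X$.

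\begin{lemma}\label{L.fast}
For each $M$ there is $C(M)\ge1$ such that, for all sufficiently small real $\delta$, the operator
\[
\cD_\delta(g,V):=\delta\,\pd_\alpha^{-1}\pd_tg-Ag+\ell_V
\]
has a right inverse $\cH_\kappa(H^s_\sharp(S))\to\cH_\kappa(X\times\CC^2)$ of norm at most $C(M)$. The time-independent operator $\cD_0:X\times\CC^2\to H^s_\sharp(S)$ is invertible, with the same bound.
\end{lemma}

\begin{proof}
The component of the right side in $\ker A$ determines $V$. The angular Fourier modes are orthogonal in $X$ and are preserved by $A$. On the mode $m\ne0$, the symbol of the operator is $-(A+\zeta)$, where $\zeta=\delta(\kappa+\mu)/(im)$. For $\mu\in\Gamma$, the point $\zeta$ lies within distance $|\delta|\kappa$ of the lines $e^{\pm i\beta}\RR$. The resolvent of the bounded operator $A|_X$ is bounded on a fixed neighborhood of these lines. Lemma \ref{L.sector}(ii) now applies.
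\end{proof}

\subsection{The ansatz}
For each profile, fix a radial cutoff $\chi_S$ supported in the interior of $S$, equal to $1$ on an open radial set $S'\supset\supp\nabla q^M$. For small $f\in H^s_\sharp(S)$, define
\[
\Phi_f(x):=\big(1+2\chi_Sf/|x|^2\big)^{1/2}x .
\]
In the variables $I=r^2/2$ and $\alpha$, this map is $(I,\alpha)\mapsto(I+f,\alpha)$ on $S'$. For radial $q\in C_c^\infty$ with $\supp\nabla q\subset S'$, put
\[
\cE_q(f):=\cK_{\Phi_f}(q\det D\Phi_f)\big|_S+(1-\chi_S)\Omega f ,
\]
where $\Omega$ is that of $q^M$. By Lemma \ref{L.analytic}, $\cE_q(f)\in H^s(S)$ is holomorphic in $(q,f)$. By \eqref{E.pullback}, $\Pi\cE_q(0)=0$ and $D\cE_{q^M}(0)=A$.

We look for a solution of \eqref{E.SQG} of the form
\begin{equation}\label{E.ansatz}
\theta=\bar\vt'\circ\Phi^{-1}+\sum_j\theta_j,\qquad \theta_j(t,x)=\frac{L_j}{\delta_j}\,\big(q_j\circ\Phi_{f_j}^{-1}\big)\Big(\frac{x-z_j(t)}{L_j}\Big),
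\end{equation}
where $\bar\vt'$ is close to $\bar\vt$ and $q_j$ is close to some $q^{M_j}$. The index runs over the disjoint union of $\{1,\dots,N\}$, the \emph{small vortices}, and $\cJ$, the \emph{rings}. Let $\psi_j=\Li\theta_j$ and $\psi_j^c=\psi-\psi_j$.

A stream function $H$ moves points according to $\dot I=\pd_\alpha H$ and $\dot\alpha=-\pd_IH$. It therefore transports the curves $\alpha\mapsto(I+f,\alpha)$ exactly when $\pd_tf=\pd_\alpha[H(I+f,\alpha)]$. In the variable $(x-z_j)/L_j$, and dropping the index, we conclude that $\theta_j$ is transported by $\np\psi$ provided that
\begin{equation}\label{E.level}
\pd_\alpha^{-1}\pd_tf=\Pi\Big[\delta^{-1}\cE_q(f)+L^{-2}\psi^c(z+L\Phi_f)-L^{-1}\ell_{\dot z}\circ\Phi_f\Big].
\end{equation}

We substitute $f=\delta\nu g$, with $g\in X$, and introduce an unknown $V\in\CC^2$ as follows.
\begin{itemize}
\item For a small vortex, $L$ is small, $q=q^1$, $\delta=L^3\gamma_j^{-1}\int q^1$ and $\nu=L^{-1/2}$. We set
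\begin{equation}\label{E.small}
\dot z=\np\psi^c(z)+L^{1/2}V,\qquad\phi(x)=L^{-3/2}\big[\psi^c(z+Lx)-\psi^c(z)-L\nabla\psi^c(z)\cdot x\big].
\end{equation}
\item For a ring, $L$ is large, $\delta=L^{1-2M}$, $\nu=L^{-5/2}$ and $z=c_j+L^{-1}\tilde z$. We set
\begin{equation}\label{E.ring}
\pd_t\tilde z=L^{-1/2}V,\qquad\phi(x)=L^{1/2}\psi^c(z+Lx).
\end{equation}
\end{itemize}
In both cases, \eqref{E.level} becomes
\begin{equation}\label{E.g}
\cD_\delta(g,V)=\cN,\qquad\cN:=\Pi\Big[(\delta\nu)^{-1}\cE_q(\delta\nu g)-Ag+\phi\circ\Phi_f+\ell_V-\ell_V\circ\Phi_f\Big].
\end{equation}
Fix a compact complex neighborhood $\widetilde S$ of $S$ on which $\re x^2>0$. For $\|g\|_s,|V|\le1$ and small $\delta\nu$ we have
\begin{equation}\label{E.Nbound}
\|\cN\|_s\le C_M\Big(\|q-q^M\|_s+|\delta|\nu+\sup_{\widetilde S}|\phi-\mathrm{const}|\Big).
\end{equation}

Let $W$ collect all the unknowns $g_j$, $V_j$ and $\tilde z_j$. Let $\cC$ be the set of complex configurations such that
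\[
\|\bar\vt'-\bar\vt\|_{H^s_\DD}<d,\qquad \operatorname{dist}_{\cX^s}\big((\xi,(z_i-y_i)_{i\le N}),\,Y^0(\Sigma)\big)<d,\qquad\|W\|<1 .
\]
We fix $d>0$ so small that the conditions defining $\cU^s$ hold uniformly, and $\cV$ is bounded, on a slightly larger set. Let $\BB\subset\CC^2$ be a ball centered at $0$ that contains all points within distance $1$ of $\Phi(\overline\DD)$ or of $z_1,\dots,z_N$, for all configurations in $\cC$.

The field of one component at complex points near another is defined by the integral with kernel $K$, written in the undeformed variables as in \eqref{E.pullback}. Inside a ring, we use the Taylor series of $\Li q_j$ at $0$ and add the change due to $f_j$, which is an integral over $S$. With the choices below, all these fields are holomorphic on $\cC$. For real configurations they are the actual fields.

\begin{lemma}\label{L.parameters}
For every small $\eta>0$, one can choose $M_j$ and $L_j$, and profiles $q_j$ depending affinely on $\sigma\in\cZ$, so that Lemma \ref{L.fast} applies to each component and the following hold on $\cC$ for $|\sigma|\le1$.
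\begin{itemize}
\item[(i)] $L_j\le\eta^2$ for small vortices, and $L_j\ge\eta^{-2}$ for rings.
\item[(ii)] For each ring, $|\psi_j-P_j^\sigma-C_j(\sigma)|\le\eta$ on $\BB$, where $C_j$ is an affine function of $\sigma$. Moreover, $\sum_{j\in\cJ}\theta_j=a_*$ on $\DD$.
\item[(iii)] For each component, the right side of \eqref{E.Nbound} is at most $\eta/C(M_j)$. It can be made smaller than any prescribed positive number depending on $M_j$.
\item[(iv)] For real configurations, $|\int\theta_i\nabla\psi_j|\le\eta$ for distinct rings $i$ and $j$. Each ring has nonzero integral, and its center of mass $\tilde c_j=\int x\theta_j/\int\theta_j$ satisfies $|\tilde c_j-c_j|\le\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
We first choose a common size $L$ for the small vortices. Away from $z_i$ we have
\begin{equation}\label{E.point}
\psi_i=\gamma_iK(\cdot-z_i)+O(L).
\end{equation}
If (ii) holds, then $\psi_i^c$ is bounded, up to a constant, on a fixed complex ball around $z_i$. The bound does not depend on any of the choices. Hence $\phi=O(L^{1/2})$ in \eqref{E.small}, and (iii) holds for small $L$.

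We order $\cJ$ and choose the rings one at a time. Suppose that those preceding $j$ have been chosen. Let $Z\subset\CC^2$ be a compact set containing the sets $z_i+L_i\widetilde S_i$ for these rings. As each $L_i$ was chosen large, we may assume that the values of $(x-c_j)^2$ on $\BB$ and on $Z$ lie in two disjoint compact convex subsets of $\CC$.

By Runge's theorem, there is a real polynomial $\pi_j$ that is arbitrarily close to $1$ on the first set and to $0$ on the second. Then
\[
\pi_j(|x-c_j|^2)\,P_j^\sigma(x)=:\sum_{l=0}^Ma_l(\sigma)|x-c_j|^{2l}
\]
is as close as we wish to $P_j^\sigma$ on $\BB$ and to zero on $Z$. This fixes $M=M_j\ge1$.

By \eqref{E.moments}, the value $q(0)$ and the coefficients of $r^2,\dots,r^{2M}$ in $\Li q$ are independent linear functionals of $q'|_{S'}$. So there are radial $\widehat q_0,\dots,\widehat q_M\in C_c^\infty$, with gradients supported in $S'$, such that
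\[
\widehat q_0(0)=1,\qquad \widehat q_l(0)=0\ \ (l\ge1),\qquad\Li\widehat q_l=\mathrm{const}+|x|^{2l}+O(|x|^{2M+2}).
\]
Let $a=a_*$ for the first ring and $a=0$ for the others. Define
\[
q_j:=q^M+\delta L^{-1}a\,\widehat q_0+\delta\sum_{l=1}^Ma_l(\sigma)L^{2l-2}\,\widehat q_l .
\]
Since $\delta=L^{1-2M}$, we have $q_j=q^M+O(1/L)$. Also $\theta_j=a$ in the central hole.

When $f_j=0$, the stream function is $L^2\delta^{-1}(\Li q_j)((x-z_j)/L)$. The deformation $f_j=O(\delta\nu)$ changes it by $O(L^2\nu)$ in the hole. Hence, on bounded subsets of $\CC^2$ and as $L\to\infty$,
\[
\psi_j(x)=C_j(\sigma)+\sum_{l=0}^Ma_l(\sigma)\big((x-c_j)^2\big)^l+O(L^{-1/2}).
\]
This gives (ii). It also makes the contribution of ring $j$ to the function $\phi$ of each preceding ring $i$ arbitrarily small. The same is true of $\int\theta_i\nabla\psi_j=-\int(\psi_j-C_j)\nabla\theta_i=-\int\theta_j\nabla\psi_i$.

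Conversely, the core, the small vortices and the preceding rings have stream functions of size $O(1/L)$ on $z_j+L\widetilde S$. They contribute $O(L^{-1/2})$ to $\phi$ in \eqref{E.ring}. The contribution of each later ring is made small when that ring is chosen. Finally, $\int q_j\circ\Phi_{f_j}^{-1}\to\int q^M\ne0$ and $\tilde c_j-c_j=O(L^{-1}+L\delta\nu)$. Taking $L=L_j$ large completes the step.
\end{proof}

\subsection{Nonlinear theory}
In this subsection, the constants in $O(\eta)$ do not depend on the choices made in Lemma \ref{L.parameters}. We first construct the limiting state.

\begin{proposition}\label{P.steady}
For small $\eta$ there are $\sigma\in\cZ$ with $|\sigma|\le1$ and a stationary solution $\theta_\infty$ of \eqref{E.SQG} of the form \eqref{E.ansatz}, with
\[
\Phi=\id,\qquad\bar\vt'=F(h'),\qquad z_i=y_i'\ \ (i\le N),\qquad W=W'.
\]
Here $y'-y$ and $W'$ are $O(\eta)$, and $h'-h=O(\eta)$ in every $C^n(\overline\DD)$. The velocity equals $-\np G(h')$ in $B_{R+2}$. For the rings, $V_j'=0$ and $\tilde z_j'=0$.
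\end{proposition}

\begin{proof}
We set $\Phi=\id$ and $\tilde z_j=0$, and at first we omit the equations $V_j=0$ for the rings. For real $(y',W')$ near $(y,0)$, let $E'=\sum_j\psi_j-\sum_{j\in\cJ}C_j(\sigma)$. By \eqref{E.point} and Lemmas \ref{L.split} and \ref{L.parameters},
\[
E'=P+\sum_i\gamma_iK(\cdot-y_i')+O(\eta)
\]
on a fixed complex neighborhood of $\overline\DD$. We take $h'=h[E']$, which makes the core stationary. The stationary versions of \eqref{E.small} and \eqref{E.g} then read
\[
\cW(y',P)=O(\eta),\qquad (g_j,V_j)=\cD_0^{-1}\cN_j=O(\eta).
\]
By Cauchy's estimates and Lemma \ref{L.core}, the right sides also have Lipschitz constants $O(\eta)$. Since $\pd_y\cW$ is invertible, the contraction mapping theorem gives a solution within $O(\eta)$ of $(y,0)$. It depends continuously on $\sigma$.

At this point the core and the small vortices are stationary. Each ring satisfies $(u-v_j)\cdot\nabla\theta_j=0$, where $v_j=L_j^{-3/2}V_j$. Let $\mathbf F_j=\int\theta_j\nabla\psi$. Testing this equation with $x$ and with $|x|^2$ gives
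\[
\mathbf F_j^\perp=v_j\int\theta_j,\qquad\int\theta_j\,x^\perp\cdot\nabla\psi=\tilde c_j^\perp\cdot\mathbf F_j .
\]
For the core and the small vortices, the corresponding integrals vanish. By the symmetry of $K$, we have $\int\theta\nabla\psi=0$ and $\int\theta\,x^\perp\cdot\nabla\psi=0$. Therefore
\begin{equation}\label{E.identities}
\sum_{j\in\cJ}\mathbf F_j=0,\qquad\sum_{j\in\cJ}\tilde c_j^\perp\cdot\mathbf F_j=0 .
\end{equation}
The same symmetry and Lemma \ref{L.parameters} give
\[
\mathbf F_j=-\int(\theta-\theta_j)\nabla\psi_j=-\int\nabla P_j^\sigma\,d\fm+O(\eta)=-\sigma_j+O(\eta).
\]

By Brouwer's theorem, we can choose $\sigma$ so that the orthogonal projection of $(\mathbf F_j)_j$ onto $\cZ$ vanishes. This means that $\mathbf F_j=a+bc_j^\perp$ for some $a\in\RR^2$ and $b\in\RR$. By \eqref{E.identities},
\[
0=\sum_j\mathbf F_j\cdot(a+b\tilde c_j^\perp)=\sum_j|a+bc_j^\perp|^2+O(\eta)(|a|^2+b^2).
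\]
Since the $c_j$ are distinct, this forces $a=0$ and $b=0$ for small $\eta$. Hence all the $v_j$ vanish.
\end{proof}

\begin{proposition}\label{P.global}
For small $\eta$, there is a classical solution $\theta\in C([1,\infty);H^s)$ of \eqref{E.SQG}, supported in a fixed compact set, that satisfies \eqref{E.approx} on $[1,T]\times B$ and $\|\theta(t)-\theta_\infty\|_{s-1}\le Ce^{-\kappa t}$.
\end{proposition}

\begin{proof}
Fix $\sigma$, $h'$, $y'$ and $W'$ as in Proposition \ref{P.steady}. Let $\cT'$ be the transport operator of $h'$, and write $Y=(\xi,(z_i-y_i')_{i\le N})$. Let $\cV'(Y,W)$ consist of $\chi\,u\circ\Phi$, where $u$ is now the full velocity of \eqref{E.ansatz}, and of the right sides of the equations for $\dot z_i$ in \eqref{E.small}. As in \eqref{E.Y}, the core is transported and the equations for the $z_i$ hold if
\[
\pd_tY+\cT'Y=\cV'(Y,W)-\cV'(0,W').
\]
By \eqref{E.point}, Lemma \ref{L.parameters} and Proposition \ref{P.steady}, the difference $\cN_0(Y,W):=\cV'(Y,W)-\cV(Y)$ is holomorphic and $O(\eta)$, for $Y$ within $d/2$ of $Y^0(\Sigma)$ and $\|W\|<1$.

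Write $Y=Y^0+Y^1$. The full system is
\begin{align*}
\cL Y^1&=(\cT-\cT')Y^0+\big[\cG(Y)-\cG(Y^0)-D\cG(Y^0)Y^1\big]+\cN_0(Y,W)-\cN_0(0,W'),\\
\cD_{\delta_j}(g_j-g_j',V_j-V_j')&=\cN_j(Y,W)-\cN_j(0,W'),\\
\pd_t\tilde z_j&=L_j^{-1/2}V_j\qquad(j\in\cJ).
\end{align*}
We look for real $(Y^1,W-W')\in\cH_\kappa$. To the three lines we apply the right inverses from Proposition \ref{P.reduced}(c), Lemma \ref{L.fast} and Lemma \ref{L.sector}(ii), respectively. The last line has its right side in $\cH_\kappa$ because $V_j'=0$ for rings.

The term $(\cT-\cT')Y^0$ is $O(\eta)$ in $\cH_\kappa(\cX^s)$, since $Y^0\in\cH_\kappa(\cX^{s+1})$. By Lemma \ref{L.sector}(iii), the bracket is $O(\|Y^1\|^2)$ and its derivative is $O(\|Y^1\|)$. After the right inverses are applied, all the other terms have size and Lipschitz constant $O(\eta)$. This follows from Lemma \ref{L.sector}(iii) and Lemma \ref{L.parameters}(i) and (iii). We thus have a contraction on a ball of radius $C\eta$.

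For real $t>0$, each component of \eqref{E.ansatz} is transported by the full velocity. Hence $\theta$ solves \eqref{E.SQG}. The decay and the bound on the support follow from Lemma \ref{L.sector}(i).

In $B$ we have $\theta=\bar\vt'\circ\Phi^{-1}+a_*$. The corrections to $\Phi$ and to the exterior velocity are holomorphic and $O(\eta)$ on $\Sigma$. By Cauchy's estimates, their time derivatives are $O(\eta)$ on $[1,T]$. So $(\theta-a_*,u)$ converges in $C^k([1,T]\times B)$, as $\eta\to0$, to the pair of Proposition \ref{P.reduced}(a).
\end{proof}

\section{The solution is smooth. Proof of Theorem \ref{T.main}}\label{S.smooth}

\subsection{Regularity from infinite time}
The next lemma shows that a solution inherits the smoothness of its limit, provided that the limiting flow has no exponential stretching on the relevant set.

\begin{lemma}\label{L.regularity}
Let $\theta_\infty\in C_c^\infty$ be a stationary solution with velocity $u_\infty$. Let $\theta$ be a solution on $[t_0,\infty)$ such that $\rho=\theta-\theta_\infty$ is supported in a fixed compact set. Assume that $u_\infty$ agrees on that set with a divergence-free field $\tilde u\in C_c^\infty$, and that each derivative of the flow $X_\tau$ of $\tilde u$ grows at most polynomially in $|\tau|$. If $\|\rho(t)\|_n\le Ce^{-\kappa t}$ for some integer $n\ge4$ and some $\kappa>0$, then $\|\rho(t)\|_{n+1}\le C'e^{-\kappa t}$.
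\end{lemma}

\begin{proof}
For $0<\epsilon\le1$, let $\mathsf M$ be the Fourier multiplier with symbol $m(\zeta)=\langle\zeta\rangle^{n+1}\langle\epsilon\zeta\rangle^{-1}$, and put $|f|_\epsilon=\|\mathsf Mf\|_0$. Constants are independent of $\epsilon$ unless indicated. The norm $|f|_\epsilon$ is equivalent to $\inf\{\|f_1\|_{n+1}+\epsilon^{-1}\|f_2\|_n:f=f_1+f_2\}$. Hence, for some $p$,
\begin{equation}\label{E.poly}
|f\circ X_\tau|_\epsilon\le C\langle\tau\rangle^p|f|_\epsilon .
\end{equation}

With $v=\np\Li\rho$, the equation is $\pd_t\rho+\tilde u\cdot\nabla\rho+v\cdot\nabla\theta_\infty+v\cdot\nabla\rho=0$. Thus $\rho_\tau=\rho\circ X_\tau$ satisfies
\[
(\pd_t+\pd_\tau)\rho_\tau+\mathsf B_\tau\rho_\tau+v_\tau\cdot\nabla\rho_\tau=0,\qquad v_\tau=\mathsf C_\tau\rho_\tau .
\]
After inserting cutoffs, $\mathsf B_\tau$ and $\mathsf C_\tau$ are compactly supported pseudodifferential operators of order zero. The principal symbol of $\mathsf B_\tau$ is purely imaginary. So $\mathsf B_\tau+\mathsf B_\tau^*$ has order $-1$, and $[\mathsf M,\mathsf B_\tau]$ has order $n$ uniformly in $\epsilon$. It follows that
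\[
|\langle\mathsf M\mathsf B_\tau f,\mathsf Mf\rangle|\le C_\tau\|f\|_n|f|_\epsilon
\]
for real $f$. The elementary inequality $|m(\zeta)-m(\zeta')||\zeta'|\lesssim|\zeta-\zeta'|m(\zeta')+m(\zeta-\zeta')|\zeta'|$ gives
\[
\|[\mathsf M,v_\tau\cdot\nabla]f\|_0\lesssim\|v_\tau\|_3|f|_\epsilon+|v_\tau|_\epsilon\|f\|_3 .
\]
The usual energy estimate therefore yields
\[
\big|(\pd_t+\pd_\tau)|\rho_\tau|_\epsilon^2\big|\le C_\tau e^{-\kappa t}\big(|\rho|_\epsilon+|\rho|_\epsilon^2\big),
\]
with $C_\tau$ locally bounded in $\tau$.

Define $e(t)^2=\int_{-\tau_0}^{\tau_0}e^{-\kappa|\tau|/2}|\rho_\tau(t)|_\epsilon^2\,d\tau$. By \eqref{E.poly}, $e\ge c|\rho|_\epsilon$, with $c$ independent of $\tau_0\ge1$. We differentiate in $t$ and integrate by parts in $\tau$. The derivative of the weight contributes at most $\frac\kappa2e^2$. By \eqref{E.poly}, so do the boundary terms once $\tau_0$ is fixed large. Hence
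\[
|e'(t)|\le\Big(\frac\kappa2+Ce^{-\kappa t}\Big)e(t)+Ce^{-\kappa t}.
\]
We know a priori that $e(t)\le C\epsilon^{-1}e^{-\kappa t}$. We may therefore apply Gronwall's inequality backward from $t=\infty$, which gives $e(t)\le Ce^{-\kappa t}$. It remains to let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{T.main}}
Let $\theta_\infty$ and $\theta$ be given by Propositions \ref{P.steady} and \ref{P.global}.

We first show that $\theta_\infty$ is smooth. Its core is smooth by Lemma \ref{L.core}. For any other component, we use the coordinates $(I,\alpha)$ of the variable $(x-z_j)/L_j$. Up to constants, the total stream function is
\[
H=\Li(q_j\circ\Phi_f^{-1})+\delta\nu(\phi-\ell_V).
\]
By Lemma \ref{L.parameters}(iii), we may assume that $\nabla H$ is so close to $\nabla\Li q^M$ that $\pd_IH\ne0$ on $S$. The stationary equation says that $H(I+f(I,\alpha),\alpha)=c(I)$ on $S'$, for some function $c$.

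Suppose that $\theta_\infty\in C^{n,1/2}$. Then $H\in C^{n+1,1/2}$, and its inverse $\mathcal I(c,\alpha)$ in the first variable has the same regularity. Since $f$ has zero angular mean,
\[
I=\frac1{2\pi}\int_0^{2\pi}\mathcal I(c(I),\alpha)\,d\alpha .
\]
By the inverse function theorem, $c$ and $f=\mathcal I(c(I),\alpha)-I$ are $C^{n+1,1/2}$ on $S'$. Thus $\theta_\infty\in C^{n+1,1/2}$. By induction, $\theta_\infty\in C_c^\infty$.

For large $t$, the difference $\theta-\theta_\infty$ is supported in any given neighborhood of the supports of the gradients of the components of $\theta_\infty$. Near the core, let $\tilde u$ be the field $w$ associated with $h'$. For each other component, multiply $u_\infty$ by a cutoff that depends only on the label $I$ of the streamline, is supported in $S'$, and equals $1$ near $\supp\nabla q_j$. These fields are divergence free and have disjoint supports. Each support lies in annuli foliated by regular invariant closed curves, so the derivatives of the flow grow polynomially.

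Applying Lemma \ref{L.regularity} repeatedly gives \eqref{E.decay} for every $n$ on some interval $[t_0,\infty)$. On $[1,t_0]$ the solution is bounded in $H^s$. Equation \eqref{E.SQG} is time reversible, and higher Sobolev regularity persists as long as the $H^s$ norm is bounded. Hence $\theta(t)\in H^n$ for all $n$ and all $t\ge1$. Smoothness in time follows from the equation. Undoing the time translation of Subsection \ref{SS.target} completes the proof. \qed

\smallskip
Corollary \ref{C.dense} follows by taking $B=B_m$, $k=m$ and $\ep=1/m$.

\appendix

\section{The radial profiles. Proof of Proposition \ref{P.profiles}}\label{S.profiles}

For $m\ge1$ we have
\[
\Li\big(g(r)e^{im\alpha}\big)=e^{im\alpha}\int_0^\infty K_m(r/\rho)g(\rho)\,d\rho,\qquad K_m(x):=\frac1{2\pi}\int_0^{2\pi}\frac{\cos m\alpha}{|x-e^{i\alpha}|}\,d\alpha .
\]
These kernels satisfy $K_m(1/x)=xK_m(x)$. With $a_p=4^{-p}\binom{2p}{p}$, the binomial series gives $K_m(x)=\sum_{p\ge0}a_pa_{p+m}x^{2p+m}$ for $x<1$. Hence $0<K_{m+1}\le K_m$, and $K_1(x)\to\infty$ as $x\to1$. Also $K_1(x)=\sum_{l\ge1}b_lx^{2l-1}$ for $x<1$, with positive \emph{rational} coefficients $b_l$. The function $K_1-K_m$ is continuous at $x=1$, where its value is
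\[
d_m=\frac1{2\pi}\int_0^{2\pi}\frac{\cos\alpha-\cos m\alpha}{2\sin(\alpha/2)}\,d\alpha=\frac2\pi\sum_{p=1}^{m-1}\frac1{2p+1}.
\]
For radial $q$ we have $(\Li q)'(r)=\int K_1(r/\rho)q'(\rho)\,d\rho$. If $q$ is constant near the origin, then for small $r$
\begin{equation}\label{E.moments}
q(0)=-\int q'(\rho)\,d\rho,\qquad(\Li q)'(r)=\sum_{l\ge1}b_lr^{2l-1}\int q'(\rho)\rho^{1-2l}\,d\rho .
\end{equation}

\smallskip\noindent
\textbf{Step 1.} \emph{The profile.}
Let $e_0=0$ and $e_l=2l-1$ for $l\ge1$. For small $\tau>0$ and $0\le i\le M+1$, put $r_i=\tau^i$, and define $J_i$ by
\[
\sum_{i=0}^{M+1}J_ix^i=\prod_{l=0}^M(1-\tau^{e_l}x).
\]
Then $J_0=1$, $J_{i+1}/J_i=-\tau^{e_i}(1+o(1))$ as $\tau\to0$, and
\begin{equation}\label{E.vanish}
\sum_iJ_ir_i^{-e_l}=0,\qquad0\le l\le M .
\end{equation}

Let $\varphi_\epsilon$ be smooth and nonincreasing, equal to $1$ on $[0,1-\epsilon]$ and to $0$ on $[1+\epsilon,\infty)$. We take
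\[
q(r)=\sum_iJ_i\varphi_\epsilon(r/r_i),\qquad S=\bigcup_iS_i,\qquad S_i=\{|r/r_i-1|\le2\epsilon\}.
\]
We will fix $\tau$ first and then take $\epsilon$ small. We have $-q'\,d\rho=\sum_iJ_i\,d\nu_i$, where the $\nu_i$ are the dilates by $r_i$ of one probability measure. So \eqref{E.moments} and \eqref{E.vanish} give $q(0)=0$ and the required flatness of $\Li q$.

As $\epsilon\to0$, we have $\int q\to\pi\sum_iJ_ir_i^2$, which is nonzero for small $\tau$. Moreover, $\Omega\ne0$ on $S_i$ for small $\epsilon$. Indeed, $\int K_1(r/\rho)\,d\nu_i(\rho)\to\infty$ uniformly there, while the other terms stay bounded.

It remains to find $\ker A$. The function $r\xi(r)e^{\pm im\alpha}$ belongs to it if and only if
\begin{equation}\label{E.kernel}
\sum_jJ_j\int\big[K_1(r/\rho)\xi(r)-K_m(r/\rho)\xi(\rho)\big]\,d\nu_j(\rho)=0\quad\text{on }S.
\end{equation}
We must show that $\xi=0$ if $m\ge2$, and that $\xi$ is constant if $m=1$.

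\smallskip\noindent
\textbf{Step 2.} \emph{The limiting system.}
We first prove the same statement for the finite system
\begin{equation}\label{E.matrix}
(d_m+p_i)\xi_i-\sum_{j\ne i}\frac{J_j}{J_i}K_m(r_i/r_j)\xi_j=0,\qquad p_i:=\sum_{j\ne i}\frac{J_j}{J_i}K_1(r_i/r_j).
\end{equation}

As $\tau\to0$, the terms of $p_i$ with $j>i$ are $O(\tau^2)$. Those with $j<i$ add up to $\sum_{l\ge1}b_l\sum_{j<i}t_{j,l}/t_{i,l}$, where $t_{j,l}=J_jr_j^{-e_l}$. Note that $|t_{j+1,l}/t_{j,l}|$ is comparable to $\tau^{e_j-e_l}$. So the total contribution of the indices $l\ge i$ tends to zero. For $l<i$, \eqref{E.vanish} shows that the inner sum equals $-\sum_{j\ge i}t_{j,l}/t_{i,l}$, which tends to $-1$. Thus
\[
p_i\to-\sum_{1\le l<i}b_l\in\mathbb Q,\qquad\text{and}\qquad p_0=-b_1\tau^2(1+o(1)).
\]

In the unknowns $J_i\sqrt{r_i}\,\xi_i$, the diagonal of \eqref{E.matrix} is unchanged. The off-diagonal entries become $-\sqrt{r_i/r_j}\,K_m(r_i/r_j)$. These are $O(\tau^{3|i-j|/2})$, uniformly in $m\ge1$.

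For $m\ge2$ the number $d_m$ is irrational, and $d_m\to\infty$. Hence, for small $\tau$, the diagonal entries are bounded away from zero uniformly in $m\geq2$. The matrix is then strictly diagonally dominant, and so invertible.

For $m=1$, the constants solve \eqref{E.matrix}, so we may assume that $\xi_1=0$. Delete the row and the column of index $1$. The rows $i\ge2$ are strictly diagonally dominant, because $p_i$ has a nonzero limit. Row $0$ is as well, because its remaining off-diagonal entries are $O(\tau^3)$. Hence $\xi=0$. We now fix $\tau$.

\smallskip\noindent
\textbf{Step 3.} \emph{Positive width.}
Suppose that the statement fails along a sequence $\epsilon\to0$. Then \eqref{E.kernel} has real continuous solutions with $\max_S\xi=\max_S|\xi|=1$. When $m=1$, we first subtract a constant so that $\int\xi\,d\nu_1=0$. On $S_i$, equation \eqref{E.kernel} gives
\begin{equation}\label{E.local}
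\int K_1(r/\rho)\big(\xi(r)-\xi(\rho)\big)\,d\nu_i(\rho)+\int(K_1-K_m)(r/\rho)\,\xi(\rho)\,d\nu_i(\rho)=O(1),
\end{equation}
uniformly in $m$ and $\epsilon$.

At a point where $\xi=1$, and for $m\ge m_0$, the left side is at least $\int(K_1-K_{m_0})(r/\rho)\,d\nu_i(\rho)$. This tends to $d_{m_0}$. Since $d_{m_0}\to\infty$, the values of $m$ are bounded, and we may assume that $m$ is fixed.

The first integral in \eqref{E.local} is then bounded. Evaluate it at the maximum and at the minimum of $\xi$ on $S_i$. Since $K_1(r/\rho)\to\infty$ uniformly on $S_i\times S_i$, the oscillation of $\xi$ on $S_i$ tends to zero. Along a subsequence, $\xi|_{S_i}$ therefore converges uniformly to a constant $\xi_i$. We have $\max_i|\xi_i|=1$, and $\xi_1=0$ if $m=1$.

Finally, integrate \eqref{E.kernel} against $r\,d\nu_i(r)$. The kernel $rK_1(r/\rho)$ is symmetric in $(r,\rho)$, so the first integral in \eqref{E.local} drops out. In the limit, $(\xi_i)$ solves \eqref{E.matrix}. This contradicts Step 2. \qed

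\end{document}
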